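\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hhom}{h_{\mathrm{hom}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Mapping Classes with No Entropy-Minimizing Diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed manifolds with infinitely many mapping classes in which the topological entropy of smooth diffeomorphisms has infimum zero but never vanishes. A mapping class therefore need not contain an entropy minimizer. This answers, in the $C^\infty$ category, a question going back to Shub and Sullivan. The representatives of small entropy are built by interpolating across collars, as in a device of Farb--Looijenga and Thakar. Positivity comes from Yomdin's theorem with non-unitary local coefficients. We also obtain classes in which Yomdin's homological bound is positive, equals the infimum, and is not attained.
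\end{abstract}

\maketitle

\section{Introduction}

The \emph{topological entropy} $\htop(f)$ of a self-map $f$ of a closed manifold $M$ is the exponential growth rate of the number of orbit segments that can be told apart at a small scale. The \emph{homological entropy} $\hhom(f)$ is the logarithm of the spectral radius of $f_*$ on $H_*(M;\R)$. Yomdin \cite{Yomdin} proved Shub's conjectured inequality $\htop(f)\geq\hhom(f)$ for $C^\infty$ maps. We call a diffeomorphism an \emph{entropy minimizer} if no diffeomorphism isotopic to it has smaller topological entropy. Any diffeomorphism giving equality in Yomdin's inequality is one.

In 1975, Shub and Sullivan asked whether each isotopy class has a simplest representative \cite[\S4]{SS}, and Shub returned to the question in his 2006 ICM address \cite[\S4.2, Problem 11]{ShubICM}; see also the introduction to \cite{WWKummer}. With entropy as the measure of complexity, the question is whether every mapping class contains an entropy minimizer. We show that the answer is no:

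\begin{theorem}\label{main}
For every $d\geq 17$ there are a closed connected orientable $d$-manifold $M$ and a diffeomorphism $F:M\to M$, acting trivially on $\pi_1(M)\cong\Z^3$ and on $H_*(M;\Z)$, such that:
\begin{enumerate}
\item For $k\neq0$, every smooth map homotopic to $F^k$ has positive topological entropy.
\item For $k\neq 0$ and $\epsilon>0$, some diffeomorphism isotopic to $F^k$ has topological entropy less than $\epsilon$.
\item The powers $F^k$, $k\neq0$, lie in distinct mapping classes, and none of these classes contains an entropy minimizer.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (3).]
A diffeomorphism isotopic to $F^k$ has positive entropy by (1), so (2) provides an isotopic one with smaller entropy. If $F^k$ and $F^l$ were isotopic with $k\neq l$, then $F^{k-l}$ would be homotopic to the identity. The identity has zero entropy, so this contradicts (1).
\end{proof}

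\begin{remark}
Throughout, ``smooth'' means $C^\infty$, and diffeomorphisms and isotopies are smooth. Part (1) rests on Yomdin's theorem, and we make no claim about representatives of finite smoothness. For non-invertible $C^1$ maps, a counterexample to the inequality $\htop\geq\hhom$ itself has been announced \cite{OpenAI}.
\end{remark}

\subsection{Context}

We first compare Theorem \ref{main} with what is known about minimizers, and then describe the proof.

\subsubsection{Entropy Minimizers}
Classical minimizers of positive entropy include smooth models of pseudo-Anosov maps, automorphisms of tori, and automorphisms of compact K\"ahler manifolds. Farb and Looijenga found non-holomorphic ones on K3 surfaces \cite{FL}, and Thakar found examples on a Joyce $G_2$-manifold \cite{Thakar}. Wang and Wilkinson have since studied the problem for Kummer surfaces \cite{WWKummer}, rational surfaces \cite{WWRational}, and simply connected manifolds of dimension at least six \cite{WW}. In the last setting they show that, when $\hhom(f)>0$, the iterates $f^n$ have representatives whose entropy exceeds $\hhom(f^n)$ by a bounded amount.

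To our knowledge, the earlier negative results all restrict the type of the representative. Franks and Shub found classes with $\hhom=0$ that contain no Morse--Smale diffeomorphism \cite{FS}. By \cite[Theorem 1.2]{WW}, a Smale diffeomorphism of a simply connected manifold of dimension at least six cannot attain a positive homological bound if some eigenvalue of maximal modulus has a phase that is not a root of unity. Such results leave room for a minimizer that is not hyperbolic. Theorem \ref{main} excludes every smooth map in the homotopy class.

The phenomenon is not confined to zero entropy:

\begin{corollary}\label{product}
Let $g$ be a diffeomorphism of a closed manifold $X$ with $\htop(g)=\hhom(g)$, such as a hyperbolic toral automorphism or one of the minimizers of \cite{FL,Thakar}. Then the infimum of topological entropy over the mapping class of $F\times g$ equals $\hhom(F\times g)=\hhom(g)$. No smooth map homotopic to $F\times g$ attains it.
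\end{corollary}

\begin{proof}
The K\"unneth formula gives $\hhom(F\times g)=\hhom(g)$. Entropy is additive on products, so (2) of Theorem \ref{main} gives representatives with entropy arbitrarily close to $\hhom(g)$. Theorem \ref{lower} below shows that every smooth map homotopic to $F\times g$ has strictly larger entropy.
\end{proof}

\subsubsection{Collars and Twisted Coefficients}
Our argument shares some features with the scheme of \cite{Thakar}, which follows \cite{FL}. There a mapping class is prescribed by an integer matrix, and the spectrum of that matrix bounds entropy from below through Yomdin's theorem. A good representative is then assembled from simple pieces. Where the pieces disagree, they are joined by a path of maps spread across a collar, and the collar is shown to add no entropy.

We work with a matrix $U$ over $\Z[x^{\pm1},y^{\pm1}]$, which the mapping class remembers only modulo the polynomial $2-x-y$. Modulo this polynomial, the powers of $U$ can be rewritten with coefficients of arbitrarily slow exponential growth. The homotopies that carry out the rewriting are complicated, but we place all of them in collars consisting of wandering points. This proves (2).

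The rewriting raises degrees, which geometrically means that orbits drift quickly in a $\Z^2$-cover of $M$. Any one map has a finite drift $\nu$, and we show that its entropy is at least $1/(2\nu+2)$. This proves (1).

Several other ingredients have precedents. Fried introduced entropy bounds from cohomology with unitary local coefficients \cite{Fried}; here the coefficients must be non-unitary. Our normal form on $3$-cells is a simple case of the fitting procedure of Shub--Sullivan \cite{SS}, extended to non-simply connected manifolds by Maller \cite{Maller}. Treating high iterates first is also the approach of \cite{WW}. Lemma \ref{thick} belongs to Wall's theory of stable thickenings \cite{Wall}.

\subsection{Outline of the paper}
We construct $M$ and $F$ in Section 2. Section 3 proves the inequality between entropy and drift, and with it (1) of Theorem \ref{main}. Section 4 proves (2) by three collar constructions. Section 5 describes how minimizing sequences diverge and lists some questions that we leave open.

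\section{Construction of the Mapping Class}

Let $R=\Z[x^{\pm1},y^{\pm1}]$ be the group ring of $\pi_1(T^2)=\Z^2$, with $\gamma=(\gamma_1,\gamma_2)$ corresponding to $x^{\gamma_1}y^{\gamma_2}$. Put
$$p=2-x-y,\qquad U=\begin{pmatrix}1&x-1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y-1&1\end{pmatrix}\in SL(2,R).$$
The entries of $U$ and $U^{-1}$ are polynomials of degree at most $2$, and $U(1,1)$ is the identity. The complex line $p=0$ meets the torus $|x|=|y|=1$ only at $(1,1)$, and there the two share the tangent direction $(i,-i)$. The first fact will give (2) and the second will give (1).

For a $2\times2$ matrix $C$ over $\Z[x,y]$, let $\|C\|_1$ be the sum of the absolute values of all coefficients of all entries. Let $\deg C$ be the largest total degree that occurs, and set
$$\Lambda(C)=(1+\|C\|_1)(1+\deg C).$$
The letter $A$ denotes a constant $\geq1$ that depends only on the choices fixed in this section, and never on $C$ or on an exponent $n$. Its value may change from line to line.

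\subsection{A polyhedron}

Let $L=T^2\vee S^2\vee S^2$, triangulated. Its universal cover $\widetilde L$ is a plane with two spheres attached at each lattice point. Thus $\pi_2(L)=H_2(\widetilde L)$ is a free $R$-module on the classes $s_1,s_2$ of the two spheres.

Take two unit cubes $\Delta_1,\Delta_2$ of dimension $3$ and piecewise linear maps $\partial\Delta_j\to L$ representing $ps_j$. Let $L'$ be the simplicial mapping cylinder of the resulting map $\partial\Delta_1\sqcup\partial\Delta_2\to L$, and let $r:L'\to L$ be a piecewise linear deformation retraction. Define
$$K=L'\cup\Delta_1\cup\Delta_2 .$$
This is a compact $3$-dimensional polyhedron with $\pi_1(K)=\Z^2$, and the cubes are disjoint from $L$. We fix a piecewise linear embedding $K\subset\R^7$ and use it to measure distances.

In the universal cover, the boundary map
\begin{equation}\label{boundary}
R^2=H_3(\widetilde K,\widetilde{L}')\longrightarrow H_2(\widetilde{L}')=R^2
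\end{equation}
is multiplication by $p$, which is injective. So the only reduced homology of $\widetilde K$ is $H_2(\widetilde K)=\pi_2(K)=(R/p)^2$. A self-map of $K$ that is the identity on $T^2$ will always be lifted so as to fix the plane.

\begin{lemma}\label{ell}
For each $2\times 2$ matrix $C$ over $\Z[x,y]$ there is an $A\Lambda(C)$-Lipschitz map $\ell_C:L\to L$ that is the identity on $T^2$ and sends $s_j$ to $\sum_iC_{ij}s_i$.
\end{lemma}

\begin{proof}
The class $\pm\gamma s_i$ is represented by a map from a square to $L$ that sends the boundary to the base point and has Lipschitz constant at most $A(1+|\gamma_1|+|\gamma_2|)$. Indeed, let a central square cover the $i$-th sphere, and let the surrounding annulus run along the loop $\gamma$. The class $\sum_iC_{ij}s_i$ is a sum of at most $\|C\|_1$ such terms. Place the corresponding maps side by side in a fixed square inside the $j$-th sphere, and send the rest of that sphere to the base point.
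\end{proof}

The map $\ell_U\circ r:L'\to K$ extends over the cubes, because it sends $\partial\Delta_j$ to a multiple of $p$. Let $\phi:K\to K$ be an extension. It is the identity on $T^2$ and acts on $H_2(\widetilde K)$ by $U$, so it is a homotopy equivalence by Whitehead's theorem. It has a homotopy inverse relative to $T^2$ \cite[Proposition 0.19]{Hatcher}, which we write $\phi^{-1}$. For every $n\in\Z$, the map $\phi^n$ is then the identity on $T^2$ and acts on $\pi_2(K)$ by $U^n$ modulo $p$.

Since \eqref{boundary} is injective, $\phi$ acts by $U$ on $H_3(\widetilde K,\widetilde{L}')$ as well. Setting $x=y=1$, we see that $H_*(K;\Z)$ is free and that $\phi$ acts trivially on it.

\subsection{Thickening}

Let $N_0\subset\R^7$ be a smooth compact regular neighborhood of $K$ \cite{HirschReg}. We take it inside the interior of a piecewise linear regular neighborhood $N_0^+$, and we fix a piecewise linear, hence Lipschitz, retraction $q:N_0^+\to K$. Let
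$$N=N_0\times B^{d-8}\subset\R^{d-1},$$
with its corners rounded, where $B^{d-8}$ is the closed unit ball. We identify homotopy classes of self-maps of $K$, $N_0$ and $N$ by means of the inclusions.

Call a smooth embedding $e:N\to N$ \emph{untwisted} if its derivative $De:N\to GL(d-1,\R)$ is homotopic to the constant map at the identity. This property is preserved by isotopy, by composition, and by inverting a diffeomorphism.

Every homotopy class contains an untwisted embedding, given by a formula of H\'enon type. Write points of $N$ as $(u,v,w)\in\R^7\times\R^7\times\R^{d-15}$. For a smooth map $G:N_0\to\Int N_0$ and small $\eta>0$, put
\begin{equation}\label{henon}
e_{G,\eta}(u,v,w)=\big(G(u)+\eta v,\,-\eta u,\,\eta w\big).
\end{equation}
This map is injective, takes $N$ into $\Int N$, and is homotopic to $G$. Its Jacobian determinant is $\eta^{d-1}$ regardless of the block $DG$. So it is an embedding, and scaling that block to zero shows that it is untwisted.

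\begin{lemma}\label{thick}
\begin{enumerate}
\item[(a)] Homotopic untwisted embeddings $e_0,e_1:N\to\Int N$ are isotopic through embeddings into $\Int N$.
\item[(b)] An embedding $e:N\to\Int N$ that is a homotopy equivalence is isotopic, through embeddings into $N$, to a diffeomorphism of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The core $N_0\times0$ has dimension $7$, and $\dim N\geq 16=2\cdot7+2$. So the restrictions of $e_0$ and $e_1$ to the core are isotopic by general position. By isotopy extension we may assume that they agree. Along the core we then have
$$De_1=De_0\cdot\begin{pmatrix}I&*\\0&\kappa\end{pmatrix},\qquad \kappa:N_0\to GL(d-8,\R).$$
Both embeddings are untwisted, so $\kappa$ is homotopic to the constant identity map in $GL(d-1,\R)$. Since $N_0$ has the homotopy type of a $3$-complex and $d-8\geq9$, the same holds in $GL(d-8,\R)$. Now shrink $N$ along a collar of $\partial N_0$ and towards the core. The uniqueness theorem for tubular neighborhoods \cite[Chapter 4]{HirschDT} gives the isotopy.

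(b) Let $W=N\setminus e(\Int N)$. The spine of $N$ has codimension at least $3$, so $\pi_1(\partial N)\cong\pi_1(N)$. By van Kampen's theorem, both boundary components of $W$ have the same fundamental group $\Z^2$ as $W$. By excision in the universal cover, $e(\partial N)\to W$ is a homotopy equivalence, and by duality so is $\partial N\to W$. Thus $W$ is an $h$-cobordism of dimension at least $6$. The Whitehead group of $\Z^2$ vanishes \cite{BHS}, so $W$ is a product by the $s$-cobordism theorem \cite{Kervaire}. Stretching $e$ along this product gives the diffeomorphism.
\end{proof}

\subsection{The diffeomorphism}

By \eqref{henon} and Lemma \ref{thick}(b), there is an untwisted diffeomorphism $\Psi$ of $N$ homotopic to $\phi$. We may take it to be a product on a collar of the boundary. Form the double
$$P=N_-\cup\big(\partial N\times[-1,1]\big)\cup N_+,$$
where $N_\pm$ are copies of $N$. Let $\Phi:P\to P$ be $\Psi$ on $N_\pm$ and $\Psi|_{\partial N}\times\id$ on the neck. Finally, set
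$$M=P\times S^1,\qquad F=\Phi\times\id .$$

The manifold $M$ is closed, connected, orientable and $d$-dimensional. We have $\pi_1(P)=\Z^2$, and $\Phi$ acts trivially on this group. The exact sequence of $(P,N_+)$ and Lefschetz duality identify $H_j(P)$ with $H_j(K)$ for $j\leq3$, and with $H^{d-1-j}(K)$ for $j>3$. Since $\Psi$ preserves orientation, $\Phi$ acts trivially on all these groups. So $F$ acts trivially on $\pi_1(M)\cong\Z^3$ and on $H_*(M;\Z)$.

\section{Proof of (1) from Theorem \ref{main}}

The ordinary homology of $M$ detects no growth, so we twist it by characters of $\Z^2$ that lie on the line $p=0$. We use Yomdin's theorem in its volume form:

\begin{theorem}[\cite{Yomdin}; see also \cite{Gromov}]\label{yomdin}
Let $f$ be a smooth self-map of a closed Riemannian manifold $Y$, and let $c$ be a smooth map from a simplex to $Y$. Then, with volume counted with multiplicity,
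$$\limsup_{n\to\infty}\frac1n\log\Vol(f^n\circ c)\leq\htop(f).$$
\end{theorem}

\subsection{The Twisted Spectral Radius}

For $\xi>0$, let
$$z=z(\xi)=(1+i\xi,\,1-i\xi),$$
so that $p(z)=0$. For $\gamma\in\Z^2$, write $z^\gamma$ for the value at $z$ of the monomial $\gamma$. Then
\begin{equation}\label{modulus}
|z^\gamma|=(1+\xi^2)^{(\gamma_1+\gamma_2)/2}.
\end{equation}
The matrix
$$U(z)=\begin{pmatrix}1+\xi^2&i\xi\\-i\xi&1\end{pmatrix}$$
has determinant $1$ and trace $2+\xi^2$. Its eigenvalues are $\lambda^{\pm1}$, where
\begin{equation}\label{lambda}
\lambda=1+\tfrac12\xi^2+\xi\sqrt{1+\tfrac14\xi^2}\;\geq\;1+\xi .
\end{equation}
So the eigenvalue leaves the unit circle to first order in $\xi$, while the character fails to be unitary only to second order.

Let $\widetilde P$ be the universal cover of $P$. Let $\widetilde\Phi$ be the lift of $\Phi$ that acts by $U$ on $H_2(\widetilde N_+)=(R/p)^2$. It commutes with the deck transformations.

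\begin{lemma}\label{form}
For $k\neq0$ and $\xi>0$, there are a closed complex $2$-form $\omega$ on $\widetilde P$ and a smooth map $S:S^2\to\widetilde P$ such that $\gamma^*\omega=z^\gamma\omega$ for all $\gamma\in\Z^2$, and
$$\int_{\widetilde\Phi^{kn}\circ S}\omega=\lambda^{|k|n}\qqu\text{for all }n\geq0 .$$
\end{lemma}

\begin{proof}
Let $(a_1,a_2)$ be a left eigenvector of $U(z)^k$ with eigenvalue $\lambda^{|k|}$, scaled so that $a_j=1$ for some $j$. The polyhedron $K$ is homotopy equivalent to the CW complex obtained from $L$ by attaching $3$-cells along $ps_1$ and $ps_2$. On the universal cover of this complex, consider the cellular $2$-cochain that equals $z^\gamma a_i$ on $\gamma s_i$ and vanishes on the $2$-cells of the plane. It is a cocycle because $p(z)=0$. It therefore defines a class in $H^2(K;\C_z)$, where $\C_z$ is the local system determined by $z$.

Pull this class back by the folding map $P\to N_+\simeq K$. By de Rham's theorem for local coefficients, it is represented by a closed form $\omega$ on $\widetilde P$ with $\gamma^*\omega=z^\gamma\omega$. The integral of $\omega$ over a class $c_1s_1+c_2s_2\in H_2(\widetilde N_+)$ is $c_1(z)a_1+c_2(z)a_2$. If $S:S^2\to\widetilde N_+$ represents $s_j$, the integral in the statement is the $j$-th entry of $(a_1,a_2)U(z)^{kn}$. This entry is $\lambda^{|k|n}$.
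\end{proof}

\subsection{Bounding the Topological Entropy}

To cover Corollary \ref{product} as well, we allow an extra factor. Let $g$ be a smooth self-map of a closed manifold $X$, let $k\neq0$, and let $f$ be a smooth self-map of $Y=M\times X$ homotopic to $F^k\times g$.

Consider the $\Z^2$-cover $\widehat Y=\widetilde P\times S^1\times X$. Lifting a homotopy from $F^k\times g$ to $f$, starting at $\widetilde\Phi^k\times\id\times g$, gives a lift $\widehat f$ of $f$ that commutes with the deck transformations. Fix a continuous function $\tau:\widehat Y\to\R$ with
$$\tau(\gamma u)=\tau(u)+\gamma_1+\gamma_2 .$$
Then $\tau\circ\widehat f-\tau$ descends to the compact manifold $Y$, so the \emph{drift}
$$\nu(\widehat f\,)=\max_{\widehat Y}\big|\tau\circ\widehat f-\tau\big|$$
is finite.

\begin{theorem}\label{lower}
In this situation,
$$\htop(f)\;\geq\;\hhom(g)+\frac1{2\nu(\widehat f\,)+2}.$$
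\end{theorem}

\begin{proof}
Write $\nu=\nu(\widehat f\,)$, fix $\xi>0$, and take $\omega$ and $S$ from Lemma \ref{form}. Let $\mu$ be an eigenvalue of $g_*$ on some $H_l(X;\C)$ with $\log|\mu|=\hhom(g)$. Choose a smooth singular cycle $c$ representing an eigenvector for $\mu$, and a closed $l$-form $\beta$ with $\int_c\beta=1$.

Let $Z=S\times\{0\}\times c$, a compact smooth cycle in $\widehat Y$ with complex coefficients. The form $\omega\wedge\beta$ is closed, and $\widehat f$ is homotopic to $\widetilde\Phi^k\times\id\times g$. Hence
$$\int_{\widehat f^{\,n}_*Z}\omega\wedge\beta=\lambda^{|k|n}\mu^n .$$

Give $\widehat Y$ a metric lifted from $Y$. By \eqref{modulus}, the function $|\omega\wedge\beta|\,(1+\xi^2)^{-\tau/2}$ is invariant under the deck group, so it is bounded. On the support of $\widehat f^{\,n}_*Z$ we have $\tau\leq \max_Z\tau+\nu n$. Let $c_1,\dots,c_m$ be the projections to $Y$ of the simplices of $Z$. It follows that
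$$\lambda^{|k|n}|\mu|^n\leq B\,(1+\xi^2)^{\nu n/2}\sum_{i=1}^m\Vol(f^n\circ c_i),$$
with $B$ independent of $n$. Now Theorem \ref{yomdin} and \eqref{lambda} give
$$\htop(f)-\hhom(g)\;\geq\;\log(1+\xi)-\frac\nu2\log(1+\xi^2)\;\geq\;\xi-\frac{\nu+1}2\,\xi^2 .$$
Take $\xi=1/(\nu+1)$.
\end{proof}

\begin{proof}[Proof of (1) from Theorem \ref{main}]
Apply Theorem \ref{lower} with $X$ a point.
\end{proof}

\section{Proof of (2) from Theorem \ref{main}}

We first rewrite $U^n$ modulo $p$ so that it grows slowly. Two collar constructions then turn the rewritten matrices into diffeomorphisms isotopic to $\Phi^n$ whose entropy is a small multiple of $n$. A third uses the circle factor of $M$ to divide that entropy by $n$.

We will use two standard facts. By the variational principle, topological entropy is the supremum of the entropies $h_\mu$ of the ergodic invariant probability measures. By Ruelle's inequality \cite{Ruelle}, a diffeomorphism $f$ of a closed Riemannian $m$-manifold satisfies
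\begin{equation}\label{ruelle}
h_\mu(f^{-1})=h_\mu(f)\leq m\int\log^+\|Df\|\,d\mu .
\end{equation}

\subsection{Rewriting the powers of $U$}

\begin{lemma}\label{rewrite}
For every $\epsilon>0$ there is a constant $b$ with the following property. For each $n\neq0$ there is a matrix $C_n$ over $\Z[x,y]$ with
$$C_n\equiv U^n\pmod p,\qquad \Lambda(C_n)\leq b\,|n|^3e^{\epsilon|n|}.$$
\end{lemma}

\begin{proof}
We use the peak function
$$\sigma=\frac{2+x+y}4=1-\frac p4 .$$
On the torus $|x|=|y|=1$ we have $|\sigma|<1$ except at $(1,1)$, where $\sigma=1$ and $U$ is the identity. So the operator norms of $U^{\pm1}$ are at most $e^\epsilon$ near $(1,1)$, and $|\sigma|$ is bounded away from $1$ on the rest of the torus. Hence there is an integer $m\geq1$ with
$$|\sigma|^m\,\|U^{\pm1}\|\leq e^\epsilon$$
on the whole torus.

The real polynomial matrix $W_n=\sigma^{m|n|}U^n$ has degree at most $(m+2)|n|$, and its norm on the torus is at most $e^{\epsilon|n|}$. Its coefficients are Fourier coefficients, so they obey the same bound.

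Since $p$ divides $\sigma-1$ in $\R[x,y]$, we can write $W_n=U^n+pQ_n$, where $Q_n$ is a real polynomial matrix of degree less than $(m+2)|n|$. Round each coefficient of $Q_n$ to a nearest integer to get $Q_n'$, and put
$$C_n=U^n+pQ_n'=W_n+p\,(Q_n'-Q_n).$$
This matrix is integral and has degree at most $(m+2)|n|$. Each of its $O(n^2)$ coefficients has absolute value at most $e^{\epsilon|n|}+2$.
\end{proof}

\subsection{Collars in the cubes}

We have no control on the homotopy that replaces $U^n$ by $C_n$. The next lemma confines its effect to a region that is mapped into $L'$.

\begin{lemma}\label{normal}
Let $n\in\Z$, and let $C$ be a matrix over $\Z[x,y]$ with $C\equiv U^n\pmod p$. Then $\phi^n$ is homotopic to a map $g:K\to K$ such that:
\begin{enumerate}
\item[(a)] $g(L')\subset L$, and $g|_{L'}$ is $A\Lambda(C)$-Lipschitz;
\item[(b)] $g$ is locally $A\Lambda(C)$-Lipschitz on the open set $g^{-1}(K\setminus L')$.
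\end{enumerate}
\end{lemma}

\begin{proof}
The maps $\phi^n|_L$ and $\ell_C$ agree on $T^2$ and send each $s_j$ to the same element of $\pi_2(K)$. So they are homotopic as maps into $K$. By homotopy extension, $\phi^n$ is homotopic to a map $g_0$ with $g_0|_{L'}=\ell_C\circ r$. This map satisfies (a) by Lemma \ref{ell}. We will change it only inside the cubes.

The lift of $g_0$ acts by $C$ on $H_2(\widetilde{L}')$. Since \eqref{boundary} is injective, it also acts by $C$ on $H_3(\widetilde K,\widetilde{L}')$. So $g_0|_{\Delta_j}$ lifts to a map
$$(\Delta_j,\partial\Delta_j)\to(\widetilde K,\widetilde{L}')$$
whose homology class is a signed sum of $m_j\leq\|C\|_1$ lifted cubes.

We build a second map of pairs $b_j$ in the same homology class. Choose $m_j$ disjoint subcubes of side $1/(4m_j)$ in a row in the interior of $\Delta_j$. Map them by similarities onto the $m_j$ lifted cubes, with orientations given by the signs. The rest of $\Delta_j$ retracts onto the union of the boundaries of the subcubes and some arcs joining them. As $\widetilde{L}'$ is connected, we can therefore extend $b_j$ so that the rest maps into $\widetilde{L}'$. If $m_j=0$, let $b_j$ be constant.

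The pair $(\widetilde K,\widetilde{L}')$ is $2$-connected and both spaces are simply connected. By the relative Hurewicz theorem, the lift of $g_0|_{\Delta_j}$ is homotopic to $b_j$ through maps of pairs. The restriction of this homotopy to $\partial\Delta_j$ is a path of maps into $\widetilde{L}'$.

On the concentric cube of side $1/2$ in $\Delta_j$, define $g$ to be the projection of $b_j$, rescaled. On the remaining collar $\partial\Delta_j\times[0,1]$, define $g$ by the projection of that path of maps. Then $g|_{\Delta_j}$ is homotopic to $g_0|_{\Delta_j}$ relative to $\partial\Delta_j$. The collar is mapped into $L'$, so $g^{-1}(K\setminus L')$ is the union of the open subcubes. On each of them $g$ is a similarity of ratio $8m_j$ onto one of the open cubes. This gives (b).
\end{proof}

\begin{proposition}\label{embedding}
For $n$ and $C$ as in Lemma \ref{normal}, there is an untwisted embedding $e:N\to\Int N$, homotopic to $\phi^n$, such that
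$$\|De\|\leq A\Lambda(C)$$
almost everywhere with respect to every $e$-invariant probability measure.
\end{proposition}

\begin{proof}
Take $g$ from Lemma \ref{normal}, and let $G_0=g\circ q$ on $\Int N_0^+$. Consider the open subsets
$$O_1=q^{-1}\big(K\setminus(\Delta_1\cup\Delta_2)\big),\qquad O_2=G_0^{-1}(K\setminus L')$$
of $\Int N_0^+$. The map $G_0$ is locally $A\Lambda(C)$-Lipschitz on $O_1\cup O_2$. Let $E=N_0\setminus(O_1\cup O_2)$ be the compact set where we have no such bound. Then
$$G_0(E)\subset L',\qquad G_0(L')\subset L,\qquad G_0(O_1)\subset L\subset O_1 .$$
Write $E_\delta$ for the closed $\delta$-neighborhood of $E$.

We claim that the following holds for small $\delta>0$. If $u_0,u_1,\ldots\in N_0$ satisfy $|u_{j+1}-G_0(u_j)|\leq\delta$ and $u_0\in E_\delta$, then $u_j\notin E_\delta$ for all $j\geq3$. Indeed, by uniform continuity, $u_1$ is close to $L'$ and $u_2$ is close enough to $L$ to lie in $O_1$. Then $u_3$ is within $\delta$ of $L$, so it too lies in $O_1$. By induction, $\dist(u_j,L)\leq\delta$ for all $j\geq3$. Since $L$ and $E$ are disjoint compact sets, the claim follows.

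Fix such a $\delta$. Convolving $G_0$ with a sufficiently concentrated mollifier gives a smooth map $G:N_0\to\Int N_0$, homotopic to $G_0|_{N_0}$, with
$$|G-G_0|\leq\delta/2\ \text{ on }N_0,\qquad \|DG\|\leq A\Lambda(C)\ \text{ on }N_0\setminus E_\delta .$$
Let $e=e_{G,\eta}$ as in \eqref{henon}, with $\eta<\min(1,\delta/2)$ small. The $u$-coordinates of an orbit of $e$ form a sequence as in the claim. By Poincar\'e recurrence, the set $\{u\in E_\delta\}$ is therefore null for every invariant probability measure. Outside this set, $\|De\|\leq\|DG\|+\eta$.
\end{proof}

\subsection{The collar in the double}

\begin{proposition}\label{double}
Let $n\geq1$, and let $C_\pm$ be matrices over $\Z[x,y]$ with $C_\pm\equiv U^{\pm n}\pmod p$. Then $\Phi^n$ is isotopic to a diffeomorphism $f$ of $P$ with
$$\htop(f)\leq(d-1)\log\big(A\max\{\Lambda(C_+),\Lambda(C_-)\}\big).$$
\end{proposition}

\begin{proof}
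Let $e_\pm:N_\pm\to\Int N_\pm$ be the embeddings that Proposition \ref{embedding} provides for $(\pm n,C_\pm)$. Choose a vector field supported near the neck that runs along it from $N_-$ to $N_+$. A suitable time map $V$ of its flow satisfies
$$V(P\setminus\Int N_-)\subset\Int N_+,\qquad\text{or equivalently}\qquad V^{-1}(P\setminus\Int N_+)\subset\Int N_- .$$

The embedding $V\Phi^n|_{N_+}$ is isotopic to $\Psi^n$ through embeddings into $N_+$. So it is untwisted and homotopic to $\phi^n$, and Lemma \ref{thick}(a) shows that it is isotopic to $e_+$ in $\Int N_+$. By isotopy extension, there is a diffeomorphism $\alpha_+$ of $P$, supported in $\Int N_+$ and isotopic to the identity, with
$$\alpha_+V\Phi^n=e_+\quad\text{on }N_+ .$$
In the same way there is $\alpha_-$, supported in $\Int N_-$ and isotopic to the identity, with
$$\alpha_-\Phi^{-n}V^{-1}=e_-\quad\text{on }N_- .$$

Put $f=\alpha_+V\Phi^n\alpha_-^{-1}$. This diffeomorphism is isotopic to $\Phi^n$, and
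$$f|_{N_+}=e_+,\qquad f^{-1}|_{N_-}=e_-,\qquad f(P\setminus\Int N_-)\subset\Int N_+ .$$
So no point of the open neck ever returns to it, and each ergodic measure of $f$ is carried by $N_+$ or by $N_-$. Give $P$ a metric that is Euclidean on $N_\pm$. Apply \eqref{ruelle} to $f$ in the first case and to $f^{-1}$ in the second. Proposition \ref{embedding} and the variational principle then give the bound.
\end{proof}

\subsection{Collars along the circle}

The last step passes from $\Phi^n$ back to $\Phi$. It works for any diffeomorphism $\Phi$ of any closed manifold $P$.

\begin{lemma}\label{root}
If $f$ is a diffeomorphism isotopic to $\Phi^n$, with $n\geq1$, then $\Phi\times\id_{S^1}$ is isotopic to a diffeomorphism with topological entropy $\htop(f)/n$.
\end{lemma}

\begin{proof}
Write $S^1=\R/\Z$, fix $0<a<1/(2\pi n)$, and let
$$\rho(\theta)=\theta+\frac1n+a\sin(2\pi n\theta).$$
This circle diffeomorphism is the composition of the commuting maps $\theta\mapsto\theta+1/n$ and $\theta\mapsto\theta+a\sin(2\pi n\theta)$. Its only recurrent points are the points $j/(2n)$. They form two periodic orbits of period $n$, those of $0$ and of $1/(2n)$.

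Choose an isotopy $\Phi_t$ from $\Phi_0=\Phi$ to $\Phi_1=f\circ\Phi^{1-n}$. Choose a smooth function $\chi:S^1\to[0,1]$ that equals $1$ at $0$ and $1/(2n)$, and equals $0$ at the other points $j/(2n)$. Define a diffeomorphism of $P\times S^1$ by
$$H(u,\theta)=\big(\Phi_{\chi(\theta)}(u),\,\rho(\theta)\big).$$
Scaling $\chi$ to zero and deforming $\rho$ to the identity gives an isotopy from $H$ to $\Phi\times\id$.

The isotopy $\Phi_t$ is traversed in the collars between consecutive fibers $P\times\{j/(2n)\}$, and these open collars contain no recurrent points. So every ergodic measure of $H$ is carried by the fibers over one of the two periodic orbits. The return map $H^n$ on the fiber over $1/n$, and on the fiber over $3/(2n)$, is $\Phi_1\circ\Phi^{n-1}=f$. Hence $\htop(H)=\htop(f)/n$.
\end{proof}

\begin{proof}[Proof of (2) from Theorem \ref{main}]
Fix $\epsilon>0$. Apply Proposition \ref{double} to the matrices $C_{\pm n}$ of Lemma \ref{rewrite}, and then apply Lemma \ref{root}. For each $n\geq1$ we obtain a diffeomorphism $H_n$ isotopic to $F$ with
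$$\htop(H_n)\leq(d-1)\left(\epsilon+\frac{\log(Abn^3)}{n}\right).$$
The constants $A$ and $b$ do not depend on $n$, so $\htop(H_n)<d\epsilon$ for large $n$. Then $H_n^k$ is isotopic to $F^k$ and has entropy less than $|k|d\epsilon$. As $\epsilon$ was arbitrary, this proves (2).
\end{proof}

\section{Minimizing Sequences}

By (2) of Theorem \ref{main}, no lower bound for entropy that depends only on the mapping class of $F$ can be positive. This includes the bounds from unitary local systems. The bound in Theorem \ref{lower} escapes this because it depends on the representative, through its drift. It also shows why a minimizer cannot be obtained as a limit.

\begin{proposition}
Let $f_j$ be smooth maps homotopic to $F$ with $\htop(f_j)\to0$. Then no subsequence of $(f_j)$ converges uniformly.
\end{proposition}

\begin{proof}
Suppose that the sequence converges uniformly, after passing to a subsequence. Fix a large $i$ and a lift $\widehat f_i$ as in Section 3. For all $j\geq i$, the map $f_j$ is joined to $f_i$ by a homotopy along short geodesics. Lifting this homotopy gives a lift with $\nu(\widehat f_j)\leq\nu(\widehat f_i)+1$. Theorem \ref{lower} then bounds $\htop(f_j)$ away from zero, a contradiction.
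\end{proof}

Our argument needs an infinite fundamental group to define the drift, $C^\infty$ regularity to apply Yomdin's theorem, and high dimension for general position. We have not tried to optimize the dimension. The other two restrictions appear essential to the method, and they suggest the following questions.

\begin{question}[Simply Connected Manifolds]
Does every mapping class of a closed simply connected manifold contain an entropy minimizer? The classes in \cite[Theorem 1.2]{WW} with no Smale diffeomorphism attaining the homological bound are natural test cases.
\end{question}

\begin{question}[Low Regularity]
Is there an isotopy class of homeomorphisms of a closed manifold in which no homeomorphism minimizes topological entropy?
\end{question}

\end{document}
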